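\documentclass[11pt,oneside,reqno]{amsart}

\usepackage[margin=1.15in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\CP}{{\mathbb{CP}}}
\newcommand{\HP}{{\mathbb{HP}}}
\newcommand{\OP}{{\mathbb{OP}}}
\newcommand{\QP}{{\mathbb{QP}}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\F}{{\mathbb F}_2}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Zl}{{\mathbb Z}_{(2)}}
\newcommand{\Sq}{\mathrm{Sq}}
\newcommand{\Sqb}{\overline{\mathrm{Sq}}{}}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Td}{Td}
\DeclareMathOperator{\Tor}{Tor}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

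\title[Gaps and odd Euler characteristic]{On gaps in the cohomology of manifolds with odd Euler characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Adams' theorem bounds the dimension of a projective plane by $16$, while rational projective planes exist in higher dimensions. We show that the mechanism behind Adams' bound needs only one short gap in the cohomology. If the mod $2$ cohomology of a closed, oriented, topological $n$--manifold vanishes in $2\lfloor\log_2 n\rfloor+4$ consecutive degrees between $0$ and $n$, then the Euler characteristic is even. The gap may lie anywhere, and nothing is assumed about the remaining cohomology. For Spin$^c$ manifolds we obtain evenness of the intersection form, with a bound that is sharp in infinitely many dimensions. We also treat gaps in rational cohomology, extending the theorem of Kennard and Su on Spin rational projective planes, and we extend the Hopf invariant one theorem in degrees $2^j$ to spaces with any fixed number of cells. The main tool is a relation among the Steenrod squares that cross a gap, valid in the presence of torsion.
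\end{abstract}

\maketitle

The planes $\CP^2$, $\HP^2$, and $\OP^2$ have odd Euler characteristic and no cohomology strictly between degree zero and the middle degree. Adams \cite{Adams60} proved that, with mod $2$ coefficients, these two properties are incompatible above dimension $16$. With rational coefficients they are compatible. A rational projective plane, or $\QP^2$, is a closed, simply connected, smooth manifold with rational cohomology $\Q[\alpha]/\langle\alpha^3\rangle$. Su \cite{Su14} found one in dimension $32$, and Kennard and Su \cite{KennardSu19} found others in dimensions $128$ and $256$. They also showed that no $\QP^2$ of dimension greater than $16$ is Spin.

These results raise the question of how sparse the cohomology of a manifold with odd Euler characteristic can be. Adams' theorem says that a high dimensional $\QP^2$ has some $2$--torsion. We prove that the torsion must be spread throughout the whole range of degrees, as a consequence of a statement about all oriented manifolds.

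Given integers $s<t$, we say that a space or spectrum $X$ has a \emph{gap} $(s,t)$ of \emph{width} $g=t-s$ if
\[H^i(X;\F)=0\quad\text{for }2s<i<2t.\]
For a manifold or Poincar\'e complex of dimension $n$, we always require $0\leq s<t\leq n/2$.

\begin{maintheorem}\label{thm:Manifolds}
Let $M$ be a closed, oriented, topological $n$--manifold with a gap of width $g$.
\begin{enumerate}
\item If the Euler characteristic $\chi(M)$ is odd, then $n\geq 2^{g-1}$.
\item If $M$ is smooth and Spin$^c$, and its intersection form is odd, then $n\geq 2^g$.
\end{enumerate}
Equality occurs in \emph{(2)} for every $g$ divisible by four.
\end{maintheorem}

The first case of equality is the Cayley plane. Part (1) implies that, when $\chi(M)$ is odd, any $2\lfloor\log_2n\rfloor+4$ consecutive degrees between $0$ and $n$ include one with nonzero mod $2$ cohomology (Corollary \ref{cor:Dense}).

For highly connected smooth manifolds, where $s=0$, Theorem \ref{thm:Manifolds} follows from Stong's calculation of the cohomology of the connective covers of $BO$ (see \cite{Stong63}, and \cite{Hoekzema17} for the application to the Euler characteristic). That argument uses the triviality of the tangent bundle over a skeleton. Here the gap may be preceded by arbitrary cohomology, with arbitrary torsion and characteristic classes.

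The existence of a $\QP^2$ in dimension $32$ shows that Part (1) fails for gaps in rational cohomology. With a tangential structure, we can prove a rational statement.

\begin{maintheorem}\label{thm:Rational}
Let $M$ be a closed, smooth $n$--manifold with odd Euler characteristic. Assume $H^i(M;\Q)=0$ for $2s<i<2t$, where $0\leq s<t\leq n/2$.
\begin{enumerate}
\item If $M$ is stably almost complex, then $n\geq 2^{t-s-1}$.
\item If $M$ is Spin$^c$, then $n\geq 2^{t-2s-1}$.
\end{enumerate}
\end{maintheorem}

For a $\QP^2$ we take $s=0$ and $t=n/4$, and Part (2) gives $n\leq 20$. Since a $\QP^2$ has dimension four or a multiple of eight \cite{Su14}, this recovers the non-existence of a Spin $\QP^2$ above dimension $16$. The closest results to Part (1) that we know concern almost complex manifolds with rational cohomology in three degrees \cite{Su22}, and stably almost complex manifolds with at most two specified nonzero Chern numbers \cite{LiLin26}.

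Theorem \ref{thm:Manifolds} comes from a result in stable homotopy theory. Write $\Sqb=\sum\Sqb^i$ for the inverse of the total Steenrod square. We call a mod $2$ cohomology class \emph{integral} if it is the reduction of a class with integer coefficients.

\begin{maintheorem}\label{thm:Squares}
Let $X$ be a finite spectrum with a gap $(s,t)$ of width $g$, where $s\geq0$. Let $x\in H^0(X;\F)$, and assume $\Sqb^{2m}x$ is integral for $0\leq m\leq s$. If $t\leq r<2^{g-2}$, then $\Sqb^{2r}x$ evaluates to zero on $H_{2r}(X;\Z)$. For every $g$ divisible by four, the conclusion can fail at $r=2^{g-2}$.
\end{maintheorem}

In the classical results of this kind, due to Adams \cite{Adams60} and to Adams and Atiyah \cite{AdamsAtiyah66}, the gap begins at the degree of $x$. Kuhn \cite{Kuhn95,Kuhn08} and Jiang \cite{Jiang04} studied other gaps under hypotheses on the cohomology as a module over the Steenrod algebra, and Harper and Kennard \cite{HarperKennard24} extended Adams' theorem to certain spaces with periodic cohomology. The relation behind Theorem \ref{thm:Squares} also gives an extension whose hypothesis is only a bound on the size of the cohomology.

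\begin{maintheorem}\label{thm:Hopf}
Let $X$ be a finite complex, and set $b=\dim H^*(X;\F)$. Suppose the square of a class in $H^n(X;\Z)$, $n>0$, takes an odd value on $H_{2n}(X;\Z)$. If $2^j$ is the largest power of two dividing $n$, then
\[2^j\leq (j+2)\,b\,2^b.\]
\end{maintheorem}

Thus, for each $b$, only finitely many powers of two occur as the dimension of an oriented Poincar\'e complex with $b$ cells and odd Euler characteristic.

The proofs follow Adams and Atiyah in comparing the denominators of the Chern character with the eigenvalues of $\psi^3$. Torsion is the difficulty, since an integral class need not lift to $K$--theory. We lift a cohomology class below the gap and a homology class above it, both to a larger theory in which such lifts are canonical. Pairing the two lifts produces a residue modulo $2^g$, and this residue is annihilated by $3^r-1$. Section \ref{sec:Congruence} carries this out. Sections \ref{sec:Nonexistence} and \ref{sec:Existence} prove Theorems \ref{thm:Manifolds} and \ref{thm:Squares}, and the last two sections prove Theorems \ref{thm:Rational} and \ref{thm:Hopf}.

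We do not decide the existence of a $\QP^2$ in any of the dimensions left open in \cite{KennardSu19}. That question depends on the prime factors of Bernoulli numerators, about which our arguments say nothing. We also make no claim that the bound in Part (1) of Theorem \ref{thm:Manifolds} is optimal.

\section{Preliminaries}\label{sec:Preliminaries}

We write $\nu_2(k)$ for the $2$--adic order of $k$ and $\wt(k)$ for the sum of its binary digits. For $k\geq 1$, we have
\begin{equation}\label{eq:Order}
\nu_2(3^k-1)=\begin{cases}1&\text{if $k$ is odd,}\\ \nu_2(k)+2&\text{if $k$ is even.}\end{cases}
\end{equation}
All spectra are localized at two. A mod $2$ class on a finite spectrum is integral if and only if it lifts to $\Zl$ coefficients, so this causes no loss. We omit reduction mod $2$ from the notation. The relation $\Sq^{2k+1}=\Sq^1\Sq^{2k}$ and its conjugate $\Sqb^{2k+1}=\Sqb^{2k}\Sq^1$ imply that
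\begin{equation}\label{eq:Odd}
\Sqb^{i}\Sq^{j}=0\ \text{ for $i,j$ odd},\qquad \Sqb^{i}x=0\ \text{ for $i$ odd and $x$ integral}.
\end{equation}
Operations of positive degree evaluate to zero on a spherical homology class $\Delta$. Since $y\times\Sq\, z=\Sq(\Sqb\, y\times z)$, it follows for such a class in a smash product that
\begin{equation}\label{eq:Spherical}
\langle y\times \Sq^iz,\Delta\rangle=\langle\Sqb^iy\times z,\Delta\rangle.
\end{equation}

Let $ku$ be connective complex $K$--theory, with $ku_*=\Zl[\beta]$ and $|\beta|=2$. Let $\iota\in H^0(ku;\F)$ be the class of the ring map $ku\to H\F$. Let $\psi\colon ku\to ku$ be the stable Adams operation $\psi^3$. It is a ring map with $\psi\beta=3\beta$. We use the following known results.

\begin{enumerate}
\item[(I)] (Adams \cite{Adams61}; see also \cite[Part III, \S16]{Adams74}) There are classes $\theta_m\in H^{2m}(ku;\Zl)$ whose rational image is $2^m\mathrm{ch}_m$ and whose mod $2$ reduction is $\Sqb^{2m}\iota$. The torsion in $H^*(ku;\Zl)$ has exponent two.
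\item[(II)] (Morgan--Sullivan \cite{MorganSullivan74}; see also \cite{BrumfielMorgan76,TaylorWilliams79}) The square of the total Wu class of a stable oriented topological bundle lifts to $\Zl$ coefficients.
\item[(III)] (Brumfiel--Morgan \cite{BrumfielMorgan76}) The square of the total Wu class of a stable oriented spherical fibration lifts to $\Z/8$ coefficients.
\end{enumerate}

By (I), a class in $H^*(ku;\Zl)$ is determined by its rational image and its mod $2$ reduction. Regarding $\beta$ as a map $\Sigma^2ku\to ku$, we deduce that
\begin{equation}\label{eq:Theta}
\theta_m\circ\psi=3^m\theta_m\quad\text{and}\quad\theta_{m+1}\circ\beta=2\theta_{m}.
\end{equation}

Finally, let $M$ be a connected, oriented Poincar\'e complex of dimension $n$, with total Wu class $v=\sum v_i$ and Spivak normal fibration $\zeta$. We place all Thom classes in degree zero. Wu's formula gives
\begin{equation}\label{eq:Wu}
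\Sqb\, U_\zeta=v\,U_\zeta\quad\text{and}\quad\Sqb\, U_{2\zeta}=v^2\,U_{2\zeta}.
\end{equation}
If $\chi(M)$ is odd, then $n$ is divisible by four. For even $n$, the class $v_{n/2}$ is the characteristic element of the mod $2$ intersection form, so
\begin{equation}\label{eq:Euler}
\chi(M)\equiv\langle v_{n/2}^2,[M]\rangle\pmod 2.
\end{equation}

\section{Reducing to a single congruence}\label{sec:Congruence}

For $r>0$, the identity $\Sqb\,\Sq=1$ and \eqref{eq:Odd} give
\begin{equation}\label{eq:Full}
\sum_{k=0}^r\Sqb^{2r-2k}\Sq^{2k}=0.
\end{equation}
A gap separates this sum into two parts. We show that, between integral classes, the two parts vanish separately.

\begin{theorem}\label{thm:Cut}
Let $X$ be a finite spectrum with a gap $(s,t)$ of width $g$, and assume $0\leq s<t\leq r$. Let $x\in H^0(X;\Zl)$ and $a\in H_{2r}(X;\Zl)$. If $2^g$ does not divide $3^r-1$, then
\[\sum_{k=0}^s\langle\Sqb^{2r-2k}\Sq^{2k}x,a\rangle=0\quad\text{and}\quad\sum_{k=t}^r\langle\Sqb^{2r-2k}\Sq^{2k}x,a\rangle=0.\]
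\end{theorem}

The proof requires two lemmas about an auxiliary spectrum. Let $R$ be the cofiber of the Kahn--Priddy map $\Sigma^\infty\RP^\infty\to S^0$, and let $u\in H^0(R;\Zl)$ restrict to $1$ on $S^0$. For $i\geq2$, the class
\[e_i=\Sq^iu\]
is the nonzero element of $H^i(R;\F)$. Indeed, $R$ maps to the Thom spectrum of $1-\lambda$, where $\lambda$ is the Hopf line bundle over $\RP^\infty$. This map is an isomorphism on mod $2$ cohomology outside degree one, and every Stiefel--Whitney class of $-\lambda$ is nonzero. We also have $e_0=u$ and $e_1=0$.

For $s\geq0$, set
\[R_s=S^0\cup C\RP^{2s}\subset R\quad\text{and}\quad Q_s=R/R_s.\]
The homology of $R$ with $\Zl$ coefficients is $\Zl$ in degree zero and $\Z/2$ in each positive even degree, and it vanishes in all other degrees. The homology of $R_s$ is the part in degrees at most $2s$, and the homology of $Q_s$ is the rest. The cells of $Q_s$ have dimension at least $2s+2$. For all three spectra, the Atiyah--Hirzebruch spectral sequence for $ku$--homology is concentrated in even degrees and therefore collapses.

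The first lemma is the complex form of a known splitting of $bo\wedge R$ (see \cite{Davis74,MahowaldMilgram76}). We include the proof because we need a particular splitting.

\begin{lemma}\label{lem:Lift}
The classes $\Theta_m=\theta_m\times u$ define an equivalence
\[ku\wedge R\simeq\prod_{m\geq0}\Sigma^{2m}H\Zl.\]
For each finite spectrum $X$ and each $x\in H^0(X;\Zl)$, there is a map $\tilde x\colon X\to ku\wedge R$ such that
\[\psi\tilde x=\tilde x\quad\text{and}\quad\tilde x^*(\iota\times e_i)=\Sq^ix\ \text{ for all }i.\]
\end{lemma}

\begin{proof}
By the collapse of the spectral sequence, $ku_*(R)$ vanishes in odd degrees, $ku_{2m}(R)$ contains $\Zl\beta^m$ with index $2^m$, and $ku_{2m}(R)\to H_{2m}(R;\Zl)$ is surjective. The homomorphism $\Theta_m\colon ku_{2m}(R)\to\Zl$ sends $\beta^m$ to $2^m$. By (I) and \eqref{eq:Spherical}, its reduction mod $2$ is evaluation of $\iota\times e_{2m}$, and this is nonzero on any element mapping to a generator of $H_{2m}(R;\Zl)$. Hence $\Theta_m$ is surjective. It maps $\Zl\beta^m$ isomorphically onto $2^m\Zl$, and both quotients have order $2^m$, so it is an isomorphism.

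Now let $\tilde x$ be the unique homotopy class with $\tilde x^*\Theta_0=x$ and $\tilde x^*\Theta_m=0$ for $m>0$. By \eqref{eq:Theta}, $\psi\tilde x$ satisfies the same equations, so it equals $\tilde x$. Modulo two, we have $\sum_m\Theta_m=\Sqb\,\iota\times u$, and hence
\[\Sq\Big(\sum_m\Theta_m\Big)=\sum_i\iota\times e_i.\]
Pulling back along $\tilde x$ proves the last formula.
\end{proof}

The second lemma provides the residue modulo $2^g$.

\begin{lemma}\label{lem:Residue}
Let $r=s+g+l$, where $s,l\geq0$ and $g\geq1$. There is a homomorphism
\[\mu\colon ku_{2r}(Q_s\wedge R_l)\to\Z/2^g\]
such that $\mu(\psi P)=3^r\mu(P)$ and
\begin{equation}\label{eq:Parity}
\mu(P)\equiv\sum_{k=s+g}^r\langle\iota\times e_{2k}\times e_{2r-2k},P\rangle\pmod 2
\end{equation}
for all $P$. Here $e_{2k}$ is regarded as a class on $Q_s$, which is possible since $k>s$.
\end{lemma}

\begin{proof}
Since $ku_*(Q_s)$ is concentrated in even degrees, $ku_*(R_s)$ injects into $ku_*(R)$. The latter is torsion free by Lemma \ref{lem:Lift}, so it embeds in its rationalization $\Q[\beta]$. The collapsed spectral sequence shows that $ku_*(R_s)$ is generated over $ku_*$ by finitely many elements of degree at most $2s$. Clearing denominators, we see that it is isomorphic to an ideal $I_s$ of $ku_*$.

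The ring $ku_*$ has global dimension two, so its ideals have projective dimension at most one. Therefore $\Tor_i(I_s,I_l)=0$ for $i\geq2$, and also
\[\Tor_1(I_s,I_l)\cong\Tor_2(I_s,ku_*/I_l)=0.\]
The K\"unneth spectral sequence \cite[Theorem IV.4.1]{EKMM97} now gives
\[ku_*(R_s\wedge R_l)\cong I_s\otimes_{ku_*}I_l.\]
This module is concentrated in even degrees, so there is an exact sequence
\begin{equation}\label{eq:Exact}
ku_{2r}(R_s\wedge R_l)\to ku_{2r}(R\wedge R_l)\to ku_{2r}(Q_s\wedge R_l)\to0.
\end{equation}
The module is also generated in degrees at most $2s+2l=2r-2g$, so every element of the first group in \eqref{eq:Exact} is a multiple of $\beta^g$.

Evaluation of $\theta_r\times u\times u$ maps the middle group to $\Zl$. By \eqref{eq:Theta}, its values on multiples of $\beta^g$ are divisible by $2^g$. It therefore induces a homomorphism $\mu$ from the last group to $\Z/2^g$. The formula $\mu(\psi P)=3^r\mu(P)$ also follows from \eqref{eq:Theta}.

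By (I) and \eqref{eq:Spherical}, the parity of $\mu(P)$ is the value of
\[\iota\times\Sq^{2r}(u\times u)=\sum_{i=0}^{2r}\iota\times e_i\times e_{2r-i}\]
on a lift of $P$ to the middle group. A term with $i$ odd equals $\Sq^1(\iota\times e_{i-1}\times e_{2r-i})$, so it vanishes on homotopy classes. A term with $i=2k$ is zero unless $r-k\leq l$, because $R_l$ has no cells above dimension $2l+1$. The remaining terms are those in \eqref{eq:Parity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Cut}]
Choose a $2$--local cell structure on $X$ with one cell for each element of a basis of $H_*(X;\F)$. Let $Y$ be the $2s$--skeleton, and let $q\colon X\to Z=X/Y$ be the quotient map. The cells of $Z$ have dimension at least $2t$.

We first lift $x$. Since $ku\wedge Q_s$ has no homotopy below degree $2s+2$, every map to it from $Y$ or from $\Sigma Y$ is null. The composite of $\tilde x$ with $ku\wedge R\to ku\wedge Q_s$ therefore factors as $f\circ q$ for a unique homotopy class
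\[f\colon Z\to ku\wedge Q_s.\]
By uniqueness, $\psi f=f$. For $k>s$, the class $y_k=f^*(\iota\times e_{2k})$ satisfies $q^*y_k=\Sq^{2k}x$.

Next we lift $a$. Let $W=\Sigma^{2r}DZ$, where $DZ$ is the Spanier--Whitehead dual, and let $\Delta\colon S^{2r}\to Z\wedge W$ be the duality map. The class $q_*a$ corresponds to a class $z\in H^0(W;\Zl)$ such that
\[\langle y\times z,\Delta\rangle=\langle y,q_*a\rangle\quad\text{for all }y\in H^{2r}(Z;\F).\]
The cells of $W$ have dimension at most $2l$, where $l=r-t$. Hence every map from $W$ to $ku\wedge Q_l$ or to $\Sigma^{-1}ku\wedge Q_l$ is null. It follows that the map $\tilde z$ of Lemma \ref{lem:Lift} has a unique lift
\[h\colon W\to ku\wedge R_l.\]
Again $\psi h=h$ by uniqueness, and $h^*(\iota\times e_i)=\Sq^iz$.

Let $P\in ku_{2r}(Q_s\wedge R_l)$ be the composite
\[S^{2r}\xrightarrow{\ \Delta\ }Z\wedge W\xrightarrow{f\wedge h}ku\wedge Q_s\wedge ku\wedge R_l\longrightarrow ku\wedge Q_s\wedge R_l,\]
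where the last map multiplies the two copies of $ku$. Since $\psi$ is a ring map, $\psi P=P$. Lemma \ref{lem:Residue} then yields the congruence
\[(3^r-1)\,\mu(P)\equiv0\pmod{2^g}.\]
By the assumption on $g$, it follows that $\mu(P)$ is even. On the other hand, $\iota$ is a ring map, so \eqref{eq:Parity} and \eqref{eq:Spherical} give
\begin{align*}
\mu(P)&\equiv\sum_{k=t}^r\langle y_k\times\Sq^{2r-2k}z,\Delta\rangle
=\sum_{k=t}^r\langle\Sqb^{2r-2k}y_k,q_*a\rangle
=\sum_{k=t}^r\langle\Sqb^{2r-2k}\Sq^{2k}x,a\rangle
\end{align*}
modulo two. This proves the second identity. The first follows from \eqref{eq:Full}, because $\Sq^{2k}x=0$ for $s<k<t$.
\end{proof}

\section{Non-existence of long gaps}\label{sec:Nonexistence}

In this section, we prove the bounds in Theorems \ref{thm:Manifolds} and \ref{thm:Squares}. The examples attaining them are constructed in the next section.

\begin{proof}[Proof of the vanishing statement in Theorem \ref{thm:Squares}]
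Set $x_i=\Sqb^ix$. Keeping only the terms of degree at most $2s$ in the identity $x=\Sq\,\Sqb\, x$, we obtain
\[x=\sum_{i+j\leq 2s}\Sq^jx_i.\]
Apply $\Sqb$ and take the component of degree $2r$. Since $x$ is integral, \eqref{eq:Odd} removes the terms with $i$ odd, and then those with $j$ odd. We are left with
\[\Sqb^{2r}x=\sum_{m=0}^s\ \sum_{k=0}^{s-m}\Sqb^{2(r-m)-2k}\Sq^{2k}x_{2m}.\]
Fix $m$. The class $x_{2m}$ is integral and has degree zero on $\Sigma^{-2m}X$, which has the gap $(s-m,t-m)$ of width $g$. As $1\leq r-m<2^{g-2}$, Equation \eqref{eq:Order} gives $\nu_2(3^{r-m}-1)<g$. By Theorem \ref{thm:Cut}, the inner sum evaluates to zero on every integral homology class.
\end{proof}

We now apply this to Thom classes. The only geometric input is the integrality of certain classes below the gap, so we state the result for Poincar\'e complexes.

\begin{theorem}\label{thm:Poincare}
Let $M$ be a connected, oriented Poincar\'e complex of dimension $n$ with a gap $(s,t)$ of width $g$.
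\begin{enumerate}
\item If $v_m^2$ is integral for all $m\leq s$, and $\chi(M)$ is odd, then $n\geq2^{g-1}$.
\item If $v_{2m}$ is integral for all $m\leq s$, and the intersection form is odd, then $n\geq2^g$.
\end{enumerate}
\end{theorem}

\begin{proof}
By the Thom isomorphism, the spectra $M^\zeta$ and $M^{2\zeta}$ have the same gaps as $M$. They are bounded below with finitely generated homology, so they are finite.

For (1), suppose $n<2^{g-1}$. By \eqref{eq:Wu}, Theorem \ref{thm:Squares} applies to $x=U_{2\zeta}$ with $r=n/2$. It shows that $v_{n/2}^2U_{2\zeta}$ vanishes on the integral homology class corresponding to $[M]$. This contradicts \eqref{eq:Euler}.

For (2), choose $y\in H^{n/2}(M;\Z)$ with $\langle y^2,[M]\rangle$ odd. Then $n$ is divisible by four and $H^{n/2}(M;\F)\neq0$, so the gap lies on one side of the middle degree. If it lies above, replace it by the Poincar\'e dual gap $(n/2-t,n/2-s)$. This preserves the width and decreases $s$. We may thus assume $t\leq n/4$. If $n<2^g$, then Theorem \ref{thm:Squares} applies to $x=U_\zeta$ with $r=n/4$, and it shows that $v_{n/2}$ vanishes on $H_{n/2}(M;\Z)$. But
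\[\langle v_{n/2},y\cap[M]\rangle\equiv\langle y^2,[M]\rangle\equiv1\pmod2.\qedhere\]
\end{proof}

\begin{proof}[Proof of the inequalities in Theorem \ref{thm:Manifolds}]
Passing to a component, we may assume $M$ is connected. By (II), all of the classes $v_m^2$ are integral, so Part (1) follows from Theorem \ref{thm:Poincare}. If $M$ is smooth and Spin$^c$, then $U_\zeta$ lifts to a $ku$--theory Thom class $M^\zeta\to ku$ by \cite{ABS64}. The pullback of $\theta_m$ along this map is a lift of $\Sqb^{2m}U_\zeta=v_{2m}U_\zeta$. Hence all of the classes $v_{2m}$ are integral, and Part (2) follows as well.
\end{proof}

\begin{corollary}\label{cor:Dense}
Let $M$ be a closed, oriented, topological manifold of dimension $n>0$ with odd Euler characteristic. Among any $2\lfloor\log_2n\rfloor+4$ consecutive integers between $0$ and $n$, there is an $i$ such that $H^i(M;\F)\neq0$.
\end{corollary}

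\begin{proof}
If the cohomology vanishes in $2g$ consecutive degrees between $0$ and $n$, then $M$ has a gap of width $g$. For $g=\lfloor\log_2n\rfloor+2$ we have $2^{g-1}>n$, contrary to Theorem \ref{thm:Manifolds}.
\end{proof}

For example, a $\QP^2$ of dimension $256$ has nonzero mod $2$ cohomology in every block of twenty consecutive degrees, although its rational cohomology vanishes in degrees $1$ through $127$. Similarly, if a Morse function on a closed, oriented manifold has an odd number of critical points, then its indices meet every block of the length in Corollary \ref{cor:Dense}.

\begin{corollary}
Part \emph{(1)} of Theorem \ref{thm:Manifolds} holds for every oriented Poincar\'e complex $M$ with a gap $(s,t)$ such that $H_i(M;\Z)$ has no element of order eight for $i\leq2s$.
\end{corollary}

\begin{proof}
Let $m\leq s$. By (III), $v_m^2$ lifts to $\Z/8$ coefficients. The lift takes even values on homology classes of finite order not divisible by eight. Hence $v_m^2$ vanishes on the torsion subgroup of $H_{2m}(M;\Z)$, and it is integral by the universal coefficient theorem. Now apply Theorem \ref{thm:Poincare} to a component with odd Euler characteristic.
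\end{proof}

\begin{remark}\label{rem:Kervaire}
The restriction to integral homology in Theorem \ref{thm:Squares} is necessary. A Kervaire invariant one element of order two in stem $2^j-2$ gives a spectrum $S^0\cup e^{2^j-1}\cup_2e^{2^j}$ on which $\Sq^{2^j}$ is nonzero (see \cite{BJM87}). For $j=4$, this spectrum has the gap $(0,7)$, and $\Sqb^{16}$ is nonzero on the bottom class. For the same reason, our proof of Theorem \ref{thm:Manifolds} does not apply to non-orientable manifolds.
\end{remark}

\section{Existence in dimension \texorpdfstring{$2^g$}{2\^{}g}}\label{sec:Existence}

The following construction completes the proofs of Theorems \ref{thm:Manifolds} and \ref{thm:Squares}. It realizes, on a complex without torsion, the first Stiefel--Whitney class permitted by Stong's theorem \cite{Stong63}.

\begin{proposition}\label{prop:Sharp}
Let $g$ be a positive multiple of four, and set $N=2^{g-1}$. There is a $(2g-1)$--connected finite complex $Y$ of dimension $N$, with cells only in dimensions divisible by four, and a stable real vector bundle $\xi$ over $Y$ such that $w_i(\xi)=0$ for $0<i<N$ and $w_N(\xi)\neq0$.
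\end{proposition}

\begin{proof}
Let $k=g/2$, and let $H_1,\ldots,H_k$ be the tautological quaternionic line bundles over $(\HP^\infty)^k$. Since $k$ is even, the product of their reduced classes is a stable real bundle $\xi$ over the smash product $(\HP^\infty)^{\wedge k}$. This space is $(2g-1)$--connected, and its mod $2$ cohomology injects into
\[H^*((\CP^\infty)^k;\F)=\F[x_1,\ldots,x_k],\]
where $H_i$ has Chern roots $\pm x_i$. For $I\subset\{1,\ldots,k\}$, set $x_I=\sum_{i\in I}x_i$ and $H_I=\bigotimes_{i\in I}H_i$, with tensor products over $\C$. Then
\[\xi\otimes\C=\prod_i(H_i-2)=\sum_I(-2)^{k-|I|}H_I,\]
and $c(H_I)\equiv(1+x_I)^{2^{|I|}}$ modulo two.

The $x_I$ with $|I|$ even form a vector space of dimension $k-1$, so the polynomial $f(z)=\prod_{|I|\text{ even}}(z+x_I)$ is additive in $z$. Modulo two, we obtain
\[w(\xi)^{-2}=c(\xi\otimes\C)^{-1}=\left(\frac{f(1+x_1)}{f(1)}\right)^{2^k}=1+\left(\frac{f(x_1)}{f(1)}\right)^{2^k}.\]
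The class $f(x_1)$ is a product of $2^{k-1}$ nonzero classes of degree two. Hence the first term of positive degree in $w(\xi)^2$ lies in degree $2^{2k}=2N$, and that of $w(\xi)$ lies in degree $N$. Take $Y$ to be the $N$--skeleton.
\end{proof}

The Thom spectrum of $\xi$ has the gap $(0,g)$ and no torsion in its homology. Its Thom class satisfies $\Sqb^NU=w_N(\xi)U\neq0$. Thus the conclusion of Theorem \ref{thm:Squares} fails at $r=N/2=2^{g-2}$.

For Theorem \ref{thm:Manifolds}, let $E$ be a smooth thickening of $Y$ of dimension $2N+1$ with stable tangent bundle $\xi$ (see \cite{Wall66}), and let $M=\partial E$. Since $E$ is built from handles of index at most $N$, the inclusion $M\to E\simeq Y$ is $N$--connected. As $N\geq2g$, the manifold $M$ is $(2g-1)$--connected. In particular, it is Spin and has the gap $(0,g)$. Moreover, $H_N(M;\Z)\to H_N(Y;\Z)$ is surjective, so $v_N(M)=w_N(M)$ is nonzero on an integral homology class. Hence the intersection form of $M$ is odd, and $\dim M=2^g$. These manifolds have even Euler characteristic, so they do not bear on the sharpness of Part (1).

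\section{Gaps in rational cohomology}\label{sec:Rational}

A gap in rational cohomology need not come from a gap in any cell structure. To prove Theorem \ref{thm:Rational}, we instead lift classes to $K$--theory on $BU$, where there is no torsion, and we use the Riemann--Roch integrality theorem to handle the fundamental class.

Let $M$ be as in Theorem \ref{thm:Rational}. We may assume it is connected. Write $n=2d$, and note that $d$ is even. By Poincar\'e duality,
\begin{equation}\label{eq:DualGap}
H^i(M;\Q)=0\quad\text{for }2(d-t)<i<2(d-s).
\end{equation}
Let $B$ be the $n$--skeleton of $BU$ in its cell structure with even cells, and let $\gamma$ be the universal stable bundle over $B$. We fix a map $f\colon M\to B$, a stable bundle $\eta$, and an integer $e$ as follows.
\begin{itemize}
\item In Case (1), $f$ classifies the stable complex tangent bundle, $\eta=\gamma\oplus\bar\gamma$, and $e=s$.
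\item In Case (2), $f$ classifies $TM\otimes\C$, $\eta=\gamma$, and $e=2s$.
\end{itemize}
In both cases $f^*\eta$ is stably $TM\otimes\C$, so the class $A=\Td(\eta)$ satisfies $f^*A=\hat A(M)^2$.

For $z\in H^*(B;\Q)$, write $z_i$ for its component of degree $2i$, and set $\int z=\langle f^*z,[M]\rangle$. Let $\psi$ multiply $z_i$ by $3^i$. We use two subrings of $H^*(B;\Q)$:
\[K=\mathrm{ch}\big(K^0(B)\otimes\Zl\big)\quad\text{and}\quad L=\{z:2^iz_i\in H^{2i}(B;\Zl)\text{ for all }i\}.\]
An element of $L$ with constant term $1$ is invertible in $L$.

\begin{lemma}\label{lem:Approximate}
For $z\in L$ and $k\geq0$, there exists $y\in K$ such that $z-2^{-k}y$ vanishes in degrees at most $2k$.
\end{lemma}

\begin{proof}
As $B$ has only even cells, each class in $H^{2i}(B;\Zl)$ lifts to $ku^{2i}(B)$. It is therefore the lowest term of an element $y^{(i)}\in K$, and (I) shows that $2^{-i}y^{(i)}\in L$. Subtracting such elements from $z$ for $i=0,1,\ldots,k$ in turn, we remove its components of degree at most $2k$. Take $y=\sum_i2^{k-i}y^{(i)}$.
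\end{proof}

With the usual convention, the $ku$--theory Thom class of $-\eta$ has Chern character $A\,U_{-\eta}$. By (I), we have $A\in L$, and the same holds for the Todd class of any stable complex bundle over $B$. Moreover (I), \eqref{eq:Wu}, and \eqref{eq:Euler} give the congruence
\begin{equation}\label{eq:ToddEuler}
2^d\int A\equiv\chi(M)\pmod2
\end{equation}
(cf.\ \cite{AtiyahHirzebruch61}). Under the Thom isomorphism, the lattice $KA$ is the image of the Chern character on $B^{-\eta}$. It is therefore preserved by $\psi$.

\begin{lemma}\label{lem:Top}
If $z\in KA$ vanishes in degrees at most $2(d-t)$, then $2^e\int z\in\Zl$.
\end{lemma}

\begin{proof}
Write $z=yA$ with $y\in K$. By \eqref{eq:DualGap}, the class $f^*z$ vanishes in all degrees less than $2(d-s)$. The same is true of $f^*y$, because $A$ is invertible.

In Case (1), we have $A=\Td(\gamma)\Td(\bar\gamma)$. By Lemma \ref{lem:Approximate}, there exists $y'\in K$ such that $2^{-s}y'$ agrees with $\Td(\bar\gamma)$ in degrees at most $2s$. Terms of higher degree have zero product with $y$ after pulling back to $M$. Hence
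\[2^s\int z=\int yy'\Td(\gamma),\]
and this lies in $\Zl$ by the Riemann--Roch integrality theorem \cite{AtiyahHirzebruch59}.

In Case (2), let $c\in H^2(M;\Z)$ be the class of the Spin$^c$ structure. By the same theorem, the functional
\[\varphi(z')=\langle f^*z'\cdot\exp(c/2)\,\hat A(M)^{-1},[M]\rangle\]
takes values in $\Zl$ on $KA$. The odd Chern classes of $TM\otimes\C$ vanish rationally, so $f^*z$ has components only in the degrees $2(d-2k)$ with $0\leq k\leq l$, where $l=\lfloor s/2\rfloor$. The operator $\prod_{k=1}^l(\psi-3^{d-2k})$ preserves $KA$ and annihilates all of these components except the top one. Applying it to $z$ and then applying $\varphi$, we find that
\[\prod_{k=1}^l(3^d-3^{d-2k})\int z\in\Zl.\]
By \eqref{eq:Order}, the product has $2$--adic order $3l+\nu_2(l!)\leq4l\leq2s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Rational}]
Set $k=d-t$. For $0\leq m\leq k$, the class $A_mA^{-1}$ lies in $L$. By Lemma \ref{lem:Approximate}, there exists $z^{(m)}\in KA$ that agrees with $2^kA_m$ in degrees at most $2k$. Lemma \ref{lem:Top} applies to each of the elements
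\[(\psi-3^m)z^{(m)}\quad\text{and}\quad 2^kA-\sum_{m=0}^kz^{(m)}.\]
The first gives $2^e(3^d-3^m)\int z^{(m)}\in\Zl$. Since $1\leq d-m\leq d$, Equation \eqref{eq:Order} shows that $\nu_2(3^d-3^m)\leq h$, where $h=\lfloor\log_2d\rfloor+2$. Thus $2^{e+h}\int z^{(m)}\in\Zl$ for all $m$, and the second element gives
\[2^{k+e+h}\int A\in\Zl.\]
By \eqref{eq:ToddEuler}, the number $2^d\int A$ is a unit in $\Zl$. It follows that $d\leq k+e+h$, that is, $t-e\leq h$. Hence $2^{t-e}\leq4d=2n$, which is the assertion in both cases.
\end{proof}

\section{Cup squares in spaces with few cells}\label{sec:Hopf}

A complex with few cells has a gap a short distance below any given degree. We apply Theorem \ref{thm:Cut} to a gap just below the degree of the cup square.

\begin{proof}[Proof of Theorem \ref{thm:Hopf}]
Set $g=j+2$, and suppose that $2^j>gb\,2^b$. Then $j\geq2$, and $r=n/2$ is even and greater than $gb$. By \eqref{eq:Order}, we have $\nu_2(3^r-1)=j+1<g$.

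Let $X'=\Sigma^{-n}\Sigma^\infty X$. By hypothesis, there are integral classes $x\in H^0(X')$ and $a\in H_{2r}(X')$ with $\langle\Sq^{2r}x,a\rangle\neq0$. The $b$ open intervals
\[\big(2r-2(i+1)g,\ 2r-2ig\big),\qquad 0\leq i<b,\]
are disjoint and consist of positive numbers. Since $x$ is nonzero mod $2$, at most $b-1$ positive degrees carry mod $2$ cohomology. One of the intervals is therefore a gap $(s,t)$ of width $g$, with $s\geq0$ and $r-gb<t\leq r$.

In the second identity of Theorem \ref{thm:Cut}, the term with $k=r$ is nonzero, so another term must be nonzero. Hence
\[\Sq^{n-h}x\neq0\quad\text{for some }h\text{ with }0<h<2gb<2^j.\]
The last $j$ binary digits of $n-h$ are those of $(2^j-1)-(h-1)$, so
\[\wt(n-h)\geq j-\wt(h-1)\geq j-\log_2h.\]
The Steenrod algebra is generated by the operations $\Sq^{2^i}$. Thus some monomial of degree $n-h$ in these generators is nonzero on $x$, and it has at least $\wt(n-h)$ factors. Applying the factors to $x$ one at a time produces nonzero classes in distinct degrees. Counting $x$ itself, we obtain $b\geq\wt(n-h)+1$. Therefore
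\[2^j\leq h\,2^{b-1}<gb\,2^b,\]
which is a contradiction.
\end{proof}

\begin{corollary}
Let $M$ be a finite, oriented Poincar\'e complex of dimension $2n>0$ with odd Euler characteristic, and set $b=\dim H^*(M;\F)$ and $j=\nu_2(n)$. Then $2^j\leq(j+2)\,b\,2^b$.
\end{corollary}

\begin{proof}
The intersection form is unimodular of odd rank, so it is odd. Hence Theorem \ref{thm:Hopf} applies.
\end{proof}

\begin{remark}
It is natural to ask whether $j$ is still bounded in terms of $b$ when the square is only assumed to be nonzero in mod $2$ cohomology. By Remark \ref{rem:Kervaire}, the case of three cells in positive dimensions already includes the non-existence of Kervaire invariant one elements of order two in high stems. This is known by the theorem of Hill, Hopkins, and Ravenel \cite{HHR16}, but it is beyond the method used here.
\end{remark}

\end{document}
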